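# Abhyankar's conjecture for finite group schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a smooth connected affine curve over an algebraically closed field of characteristic $p\ge5$. We prove that a finite group scheme is a quotient of Nori's fundamental group scheme of $U$ if and only if its largest linearly reductive quotient is. For local group schemes this is Otabe's purely inseparable Abhyankar conjecture. We also prove that Nori's group of $U$ is projective, and we extend Pop's theorem on embedding problems to it. Over the function field of $U$ we solve all finite embedding problems, in every positive characteristic.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$. Let $U=\operatorname{Spec}R$ be a smooth connected affine $k$-curve, with function field $K$ and smooth completion $\bar U$. Let $\pi=\pi^N(U)$ be Nori's fundamental group scheme at a base point [No].

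Homomorphisms from $\pi$ to a finite $k$-group scheme $G$ correspond to pointed $G$-torsors. A homomorphism is surjective exactly when its torsor is *Nori-reduced*, that is, not induced from a proper subgroup scheme. These are the "quotient torsors" that replace connected Galois covers in the Galois theory of Antei and Emsalem [AE]. The inverse Galois problem asks which $G$ occur. To my knowledge, the best previous results on affine curves are the following.

* **Étale groups.** Raynaud [Ra] and Harbater [H2] proved Abhyankar's conjecture: a finite group occurs if and only if its largest prime-to-$p$ quotient does. Pop [Po] properly solved all embedding problems with quasi-$p$ kernel.
* **Local (connected) groups.** Let $\gamma$ be the $p$-rank of $\bar U$ and $n=|\bar U\setminus U|$. Otabe [O1] showed that if $G$ occurs, then $\operatorname{Hom}(G,\mathbb G_m)$ embeds in $(\mathbb Q_p/\mathbb Z_p)^{\gamma+n-1}$. The converse is his purely inseparable Abhyankar conjecture [O1, Question 3.3]. It was known for Frobenius kernels of simply connected semisimple groups [O1] and for solvable groups [O2]. Otabe, Tonini and Zhang [OTZ] proved it on $\mathbb A^1$ for nonabelian simple groups when $p>5$.
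* **Function fields.** Even the statement that every local group occurs over $k(t)$ was open. It was conjectured, for perfect $k$, by Romagny, Tonini and Zhang [RTZ, Conjecture II].

A finite group scheme $G$ is linearly reductive if and only if $G^0$ is diagonalizable and $p\nmid|G(k)|$. This class is closed under subgroups, quotients and extensions. So every $G$ has a largest linearly reductive quotient $G^{\rm lr}$.

**Theorem A.** *Let $p\ge5$. A finite $k$-group scheme $G$ is a quotient of $\pi^N(U)$ if and only if $G^{\rm lr}$ is. In particular:*

1. *Otabe's conjecture holds for every $U$ and every local $G$.*
2. *The finite quotients of $\pi^N(\mathbb A^1)$ are exactly the finite group schemes with no nontrivial linearly reductive quotient.*

**Theorem B.** *Let $p\ge5$, and let $1\to N\to G\to\bar G\to1$ be an exact sequence of finite $k$-group schemes.*

1. *Every homomorphism $\pi\to\bar G$ lifts to $G$.*
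2. *Suppose that $N$ has no nontrivial linearly reductive quotient $N/M$ with $M$ normal in $G$. Then every surjection $\pi\to\bar G$ lifts to a surjection $\pi\to G$.*

**Theorem C.** *Let $p$ be any prime, and let $G\to\bar G$ be a surjection of finite $k$-group schemes. Every Nori-reduced $\bar G$-torsor over $K$ lifts to a Nori-reduced $G$-torsor over $K$. In particular, the conjecture of Romagny–Tonini–Zhang holds over algebraically closed fields.*

Theorem A follows from B(2) with $\bar G=G^{\rm lr}$. Indeed, if $N/M$ is linearly reductive, then so is $G/M$, whence $M=N$. For A(1), the group $G^{\rm lr}$ is diagonalizable with the same characters as $G$, and this case is in [O1]. For A(2), the affine line has no nontrivial prime-to-$p$ Galois covers and no nontrivial $\mu_p$-torsors.

I do not prove Theorems A and B for $p=2,3$, because the proof uses the classification of simple Lie algebras. The étale theorems above are inputs and are not reproved.

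**Method.** Lifting a torsor through a kernel of height one amounts to finding a connection with zero $p$-curvature. We change a connection only by elements of abelian horizontal subalgebras, on which the $p$-curvature equation is additive. The key point is Proposition 3.1. If such a subalgebra has no toral quotient over the *imperfect* field $K$, the equation can be solved over all of $U$, with congruence conditions. This lets us enlarge the image of a torsor while keeping the part already realized.

The induction on chief factors follows Serre [Se] and Otabe. The additive equation is that of Artin and Milne [AM]. Working in the centralizer of the $p$-curvature is familiar from nonabelian Hodge theory in characteristic $p$ [CZ].

**Conventions.** Groups are finite $k$-group schemes unless stated otherwise, and stability under a group is meant scheme-theoretically. We have $G=G^0\rtimes G_{\rm red}$. Groups of height one correspond to restricted Lie algebras [DG]. If $N\lhd G$ has height one, its subgroups normal in $G$ correspond to the $G$-stable restricted subalgebras of $\operatorname{Lie}N$. The twist of a representation $V$ by a torsor $P$ is $V_P$, with generic fibre $V_{P,K}$. The prime $p$ is arbitrary in §§2–4 and §9.

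## 2. Lifts and connections

In §§2–6, $N\lhd G$ has height one, $\mathfrak n=\operatorname{Lie}N$, and $Q$ is the torsor of a surjection $\pi\to\bar G=G/N$.

A *lift* of $Q$ is a $G$-torsor $P$ with an isomorphism $P/N\cong Q$. As $N$ is local, isomorphism classes of lifts correspond to lifts $\pi\to G$ of the homomorphism. The *image* of $P$ is the image $H$ of that homomorphism. It satisfies $HN=G$, so it contains $G_{\rm red}$.

For any subgroup $H\supset G_{\rm red}$, the map $P/H\to U$ is finite and radicial, so it has at most one section. The image of $P$ is the smallest such $H$ for which there is a section. Since $U$ is normal, the image does not change when $U$ shrinks.

Put $\tilde R=R^{1/p}$ and $\tilde K=K^{1/p}$, and let $F:\tilde U=\operatorname{Spec}\tilde R\to U$ be the natural map.

**Lemma 2.1.** *Lifts of $Q$ exist étale locally on $U$. There is a lift $\tilde P$ of $F^*Q$ such that, for every étale-local lift $P$, the lift $F^*P$ is uniquely isomorphic to the restriction of $\tilde P$.*

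*Proof.* Embed $G$ in $\mathrm{GL}_m$. The scheme $(Q\times \mathrm{GL}_m/N)/\bar G$ is smooth and surjective over $U$. The pullback to it of $\mathrm{GL}_m\to \mathrm{GL}_m/G$ lifts $Q$. This gives étale-local lifts.

The isomorphisms between two lifts form a torsor under a group of height one. Such a torsor has at most one section over a reduced scheme. Its relative Frobenius factors through the base, so it acquires a section after pullback by $F$. Hence the local torsors $F^*P$ glue. ∎

Write $\tilde V=V_{\tilde P}$. By a *connection* we mean a connection on the $\tilde R$-module $\mathcal O(\tilde P)$ that acts by derivations, commutes with $G$, and induces the canonical connection on $\mathcal O(\tilde P/N)=\tilde R\otimes_R\mathcal O(Q)$.

Connections exist étale locally by Lemma 2.1. They form a torsor under $\tilde{\mathfrak n}\otimes\Omega_{\tilde R}$, so they exist on the affine curve $\tilde U$. Cartier descent [Ka, Theorem 5.1] identifies $R$-modules with $\tilde R$-modules with a connection of zero $p$-curvature, compatibly with tensor products. Therefore:

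> Lifts of $Q$, up to isomorphism, correspond bijectively to connections with zero $p$-curvature.

Choose $t\in\tilde K\setminus K$ and put $\partial=d/dt$. Define fractional ideals of $\tilde R$ and $R$ by
$$I=\{f\in\tilde K: f\,dt\in\Omega_{\tilde R}\},\qquad J=\{f^p:f\in I\}.$$
We identify a connection $\nabla$ with $D=\nabla_\partial$. The other connections are $D+B$ with $B\in I\tilde{\mathfrak n}$. The $p$-curvature is $\psi(D)=D^p\in J\tilde{\mathfrak n}$.

The operator $D$ acts on the generic fibre of each $\tilde V$, and we call the elements it kills *horizontal*. The element $\psi(D)$ is horizontal. If $N$ acts trivially on $V$, then $\tilde V=\tilde R\otimes V_Q$ and $D=\partial\otimes1$. Jacobson's formula gives
$$\psi(D+B)=\psi(D)+B^{[p]}+D^{p-1}(B)+\Phi,\tag{1}$$
where $\Phi$ is a sum of Lie monomials of length at least two in $B,D(B),D^2(B),\dots$.

**Lemma 2.2.** *Let $P$ be a lift with connection $D$ and image $H$. Put $\mathfrak h=\operatorname{Lie}(H\cap N)$, and let $\mathfrak h_P\subset\mathfrak n_P$ be its twist by the reduction of $P$ to $H$. For each maximal ideal $\mathfrak p\subset R$ there is an integer $n$ with the following property. If*
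$$B\in\mathfrak p^nI\tilde{\mathfrak n},\qquad \psi(D+B)=0,\qquad B\notin\tilde K\otimes\mathfrak h_P,$$
*then the lift $P'$ defined by $D+B$ has image $H'\supsetneq H$. The same $n$ works on smaller neighbourhoods of $\mathfrak p$.*

*Proof.* The curve $T=\tilde P_{\rm red}$ is finite and flat over $U$. The map $T\to P$ trivializes $P$ and gives a cocycle $c:T\times_UT\to G$.

The torsor $P$ reduces to a subgroup $H_1\supset G_{\rm red}$ if and only if $c$ factors through $H_1$. One direction is descent. For the other, $T$ is reduced and $P/H_1$ is radicial, so $T\to P$ lands in the $H_1$-subtorsor whenever there is one.

By Krull's theorem, and since $\mathcal O(G)$ is finite-dimensional, we can choose $n$ so that $c^*:\mathcal O(G)\to\mathcal O(T\times_UT)$ has the same kernel as its reduction modulo $\mathfrak p^n$.

The two connections agree on $\mathcal O(\tilde P)/\mathfrak p^n$. Taking horizontal sections identifies $P$ and $P'$ modulo $\mathfrak p^n$, compatibly with the maps from $T$. So their cocycles agree modulo $\mathfrak p^n$. The ideal of $H'$ is therefore killed by $c^*$, and $H\subset H'$.

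Suppose that $H'=H$. Apply Lemma 2.1 to $H\to\bar G$. By the uniqueness of the isomorphisms, both connections come from connections on the same $H$-subtorsor of $\tilde P$. Then $B\in\tilde K\otimes\mathfrak h_P$, a contradiction. ∎

## 3. The additive equation

An abelian restricted Lie algebra over $R$ or $K$ is a *torus* if it is spanned by its $p$-th powers. Call a finite-dimensional abelian restricted Lie algebra over $K$ *flexible* if no nonzero quotient of it is a torus. We use two remarks.

* A $p$-nilpotent element generates a flexible algebra.
* Every abelian restricted $K$-algebra $\mathfrak e$ of finite dimension contains a flexible $\mathfrak c$ such that $\mathfrak e/\mathfrak c$ is a torus. Take $\mathfrak c$ minimal with toral quotient, and note that an abelian extension of tori is a torus.

Let $\mathfrak c$ be an abelian restricted Lie algebra over $R$ that is finitely generated and projective as a module. Define
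$$\Psi=\alpha+\beta:I\otimes_R\mathfrak c\to J\mathfrak c,\qquad \alpha(f\otimes x)=f^px^{[p]},\quad \beta(f\otimes x)=\partial^{p-1}(f)\,x .$$
The map $\alpha$ is semilinear for the ring isomorphism $\tilde R\to R$, $f\mapsto f^p$. The map $\beta$ is $R$-linear; it is minus the Cartier operator. Changing $t$ only rescales the source and target, so in local computations we may take $t$ to be a local coordinate.

If $\mathfrak c\subset\tilde{\mathfrak n}$ is horizontal for $D$, then $\tilde R\otimes\mathfrak c$ embeds in $\tilde{\mathfrak n}$, and (1) becomes
$$\psi(D+B)=\psi(D)+\Psi(B)\qquad(B\in I\otimes\mathfrak c).\tag{2}$$

**Proposition 3.1.**

*(a) If $\mathfrak c_K$ is flexible, then $\Psi$ is surjective and $\ker\Psi$ spans $\tilde K\otimes\mathfrak c$ over $\tilde K$.*

*(b) If $\mathfrak c$ is a torus over $R$, then $\Psi$ is surjective.*

*Proof.* (a) Let $J\mathfrak d$, with $\mathfrak d\subset\mathfrak c$, be the largest $R$-submodule contained in the additive group $\operatorname{im}\Psi$. Then $M=\alpha^{-1}(J\mathfrak d)$ is an $\tilde R$-module. Since $\beta=\Psi-\alpha$, the $R$-module $\beta(M)$ lies in $\operatorname{im}\Psi$, hence in $J\mathfrak d$.

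Locally, write an element of $M$ as $B=\sum_{i=0}^{p-1}t^i\otimes x_i$. Then $x_i=-\beta(t^{p-1-i}B)\in\mathfrak d$. Thus $M\subset I\otimes\mathfrak d$, and we obtain
$$I\otimes_R(\mathfrak c/\mathfrak d)\ \twoheadleftarrow\ (I\otimes\mathfrak c)/M\ \overset{\alpha}{\hookrightarrow}\ J\otimes_R(\mathfrak c/\mathfrak d).\tag{3}$$

Comparing ranks shows that both maps are generically bijective. So $\mathfrak d_K$ is a restricted subalgebra and $\mathfrak c_K/\mathfrak d_K$ is a torus. By flexibility, $\mathfrak c/\mathfrak d$ has finite length $\ell$. The left side of (3) has length $p\ell$ and the right side has length $\ell$. Hence $p\ell\le\ell$, so $\ell=0$ and $\Psi$ is surjective.

Now apply this to $\mathfrak p\mathfrak c$, for a maximal ideal $\mathfrak p$. It follows that $\ker\Psi$ surjects onto the kernel of $\Psi$ modulo $\mathfrak p$. If $t$ is a uniformizer at the point, that map is
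$$\sum_{i=0}^{p-1}t^i\otimes x_i\longmapsto x_0^{[p]}-x_{p-1}\qquad(x_i\in\mathfrak c/\mathfrak p\mathfrak c).$$
Every value of $x_0$ occurs in its kernel. Nakayama's lemma gives the second assertion.

(b) Here $\alpha$ is bijective. The map $\sigma=\beta\alpha^{-1}$ satisfies $\sigma(a^pv)=a\sigma(v)$ for $a\in R$. We use a standard degree argument [An]. Choose a polynomial ring $k[z]\subset R$ over which $R$ is finite, and a $k[z]$-basis of $J\mathfrak c$. Then $\deg\sigma(v)\le\deg(v)/p+O(1)$. So $J\mathfrak c$ is a union of finite-dimensional $\sigma$-stable $k$-subspaces. On each of these $1+\sigma$ is surjective, because $\sigma$ is $p^{-1}$-linear and $k$ is algebraically closed. ∎

**Corollary 3.2.**

1. *If $\psi(D)$ lies in a flexible $K$-subalgebra of horizontal elements, then $Q$ has a lift.*
2. *Let $P,H,\mathfrak h$ be as in Lemma 2.2. If some flexible subalgebra of $\mathfrak n_{P,K}$ is not contained in $\mathfrak h_{P,K}$, then $Q$ has a lift whose image strictly contains $H$.*

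*Proof.* Let $\mathfrak c$ be the intersection of the flexible algebra with $\tilde{\mathfrak n}$. For the first statement, solve $\Psi(B)=-\psi(D)$ and use (2). For the second, apply Proposition 3.1(a) to $\mathfrak p^n\mathfrak c$, and then use Lemma 2.2. ∎

## 4. Minimal normal subgroups

A local minimal normal subgroup equals its Frobenius kernel, so it has height one. In §§4–6, $N$ is such a subgroup.

For a simple Lie algebra $S$, let $S_p\subset\operatorname{Der}S$ be the restricted subalgebra generated by $S$. The *centroid* of a Lie algebra is the endomorphism ring of its adjoint module. It is commutative if the algebra is perfect. The next lemma is a weak analogue of Block's theorem [Bl].

**Lemma 4.1.** *One of the following holds.*

* *(a) $\mathfrak n$ is abelian with zero $p$-map.*
* *(b) $\mathfrak n$ is a torus.*
* *(c) The centroid $\mathcal Z$ of $\mathfrak s=[\mathfrak n,\mathfrak n]$ is nonreduced, and $\operatorname{Spec}\mathcal Z$ is a homogeneous space under $\bar G$.*
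* *(d) $\mathfrak s=\bigoplus S_i$, where the $S_i$ are simple ideals, stable under $G^0$ and permuted transitively by $G(k)$. Moreover $\mathfrak n=\bigoplus(S_i)_p$.*

*In cases (c) and (d), $\mathfrak s$ generates $\mathfrak n$ as a restricted algebra, and $\mathfrak n$ acts faithfully on $\mathfrak s$.*

*Proof.* If $\mathfrak n$ is abelian, the span of its $p$-th powers is $0$ or $\mathfrak n$ by minimality. This gives (a) or (b).

Otherwise the centre of $\mathfrak n$ is zero. Let $\mathfrak s_0$ be a minimal nonzero $G$-submodule of $\mathfrak n$. It is an ideal. Let $\mathfrak s_{i+1}$ be the span of $\mathfrak s_i$ and the $p$-th powers of its elements. These spaces are $G$-stable and exhaust $\mathfrak n$.

The identity $\operatorname{ad}x^{[p]}=(\operatorname{ad}x)^p$ shows that $[\mathfrak n,\mathfrak n]=[\mathfrak s_0,\mathfrak s_0]$, which equals $\mathfrak s_0$ by minimality. It also shows that the centralizer of $\mathfrak s_0$ is central, hence zero. So $\mathfrak s=\mathfrak s_0$ is perfect and $\mathfrak n$ acts faithfully on it.

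The algebra $\mathfrak n$, and hence $N$, acts trivially on $\mathcal Z$ and on $\mathfrak n/\mathfrak s$. If $\mathfrak i\subsetneq\mathcal Z$ is a $G$-stable ideal, then $\mathfrak i\mathfrak s\ne\mathfrak s$ by Nakayama's lemma. So $\mathfrak i\mathfrak s=0$ and $\mathfrak i=0$. Thus $\operatorname{Spec}\mathcal Z$ is a single orbit. If it is nonreduced, we are in case (c).

Suppose that $\mathcal Z$ is reduced, so that $G^0$ acts trivially on it. Let $\mathfrak a$ be a maximal ideal of $\mathfrak s$. The coaction gives a Lie homomorphism $\mathfrak s\to(\mathfrak s/\mathfrak a)\otimes\mathcal O(G)$. Its kernel is $G$-stable and proper, hence zero. Filtering $\mathcal O(G)$ by ideals shows that each composition factor of the adjoint module $\mathfrak s$ is $\mathfrak s/g\mathfrak a$ for some $g\in G(k)$.

After translating $\mathfrak a$, there is therefore an element $\theta\in\mathcal Z$ with kernel $\mathfrak a$ whose image is a minimal ideal. As $\theta^2\neq0$, we have $\mathfrak s=\theta\mathfrak s\oplus\mathfrak a$. So $\theta\mathfrak s$ is a simple $G^0$-stable ideal. Its $G(k)$-translates span $\mathfrak s$, which gives (d). ∎

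**Lemma 4.2.** *If a subgroup $A\subset\bar G$ does not contain $\bar G^0$, then $Q/A$ has no point over the separable closure $K^s$.*

*Proof.* The map $Q/A\to Q/A\bar G^0$ is finite and radicial, and its target is a connected étale cover of $U$. A $K^s$-point would therefore give a section. Pull this section back to the connected curve $U_1=Q/\bar G^0$. We find that the $\bar G^0$-torsor $Q\to U_1$ reduces to $A\cap\bar G^0$.

Let $M\subsetneq\bar G^0$ be the smallest subgroup to which this torsor reduces. Both $M$ and the reduction are unique. So $\bar G_{\rm red}$ normalizes $M$ and preserves the reduction. Then $Q\to U$ reduces to $M\rtimes\bar G_{\rm red}$, contradicting the fact that $Q$ is Nori-reduced. ∎

**Proposition 4.3.** *In cases (a), (b) and (c), $Q$ has a lift. In cases (a) and (c), it has a lift with image $G$.*

*Proof.* In cases (a) and (b), $\psi(D)\in J\mathfrak n_Q$, and Proposition 3.1 gives a lift. In case (a), $\mathfrak n_{Q,K}$ is flexible, so a lift with maximal image has image $G$ by Corollary 3.2.

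Consider case (c), and write $\mathcal Z_K=\mathcal Z_{Q,K}$.

*Claim.* Let $D$ be a connection, and let $y\in\tilde{\mathfrak s}\otimes\tilde K$ be horizontal. Then the restricted $K$-algebra $\mathfrak c$ generated by $\mathcal Z_Ky$ is horizontal and flexible.

It is horizontal because $\mathcal Z_K$ is, and abelian because $[ay,by]=ab[y,y]=0$. Suppose that it has a nonzero toral quotient. Tori split over $K^s$, so there is a nonzero linear map $\lambda:\mathfrak c\otimes K^s\to K^s$ with $\lambda(z^{[p]})=\lambda(z)^p$. It is nonzero on some $z\in(\mathcal Z_K\otimes K^s)y$.

By Lemma 4.2, each residue field of $\mathcal Z_K\otimes K^s$ is a nontrivial purely inseparable extension of $K^s$. Since $[K^s:(K^s)^p]=p$, each contains $t$. Choose $a\in\mathcal Z_K\otimes K^s$ with all residues equal to $t$. For a large power $q$ of $p$ we have $a^q=t^q\in K$. Hence $(az)^{[q]}=t^qz^{[q]}$, as one sees in the faithful action on $\tilde{\mathfrak s}$. Applying $\lambda$ gives $t=\lambda(az)/\lambda(z)\in K^s$, which is false. This proves the claim.

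Next we find a connection with $\psi(D)\in J\tilde{\mathfrak s}$. Suppose that $\psi(D)\in J\tilde{\mathfrak s}_i$ with $i\ge1$, and put $V=\mathfrak s_i/\mathfrak s_{i-1}$. The class of $\psi(D)$ in $J\tilde V$ is horizontal, so it lies in $JV_Q$.

The map $I\tilde{\mathfrak s}_{i-1}\to J\tilde V$, $B\mapsto B^{[p]}$, is $p$-linear. Its values are horizontal, because $D(B^{[p]})=(\operatorname{ad}B)^{p-1}(DB)$ is a bracket. Its image is thus an $R$-submodule of $JV_Q$. By the definition of $\mathfrak s_i$, this image generates $J\tilde V$ over $\tilde R$, so it equals $JV_Q$ by faithful flatness. By (1), we can choose $B$ with $\psi(D+B)\in J\tilde{\mathfrak s}_{i-1}$.

By descending induction we reach $\psi(D)\in J\tilde{\mathfrak s}$. The claim and Corollary 3.2(1) now give a lift.

Finally, choose a lift $P$ with maximal image. By the claim and Corollary 3.2(2), $\mathfrak h_{P,K}\supset\mathfrak s_{P,K}$. Thus $\mathfrak h=\mathfrak n$, and the image is $G$. ∎

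## 5. Case (d): classical algebras

From here through §8 we assume $p\ge5$. By the Block–Wilson–Strade–Premet theorem [PS, Str], every simple Lie algebra is classical, of Cartan type, or a Melikian algebra.

A classical simple Lie algebra $S$ is the derived algebra of $\operatorname{Lie}\mathbf H$, for an adjoint simple algebraic group $\mathbf H$. It is restricted and generated by its root vectors. We use three standard facts.

* $\operatorname{Aut}S=\operatorname{Aut}\mathbf H$ as group schemes ([Ste]; see [KY, Theorem 6.8] for smoothness).
* A semisimple group over the function field of a $k$-curve has a Borel subgroup [BS, 8.6].
* Over an affine base, a Borel subgroup contains a maximal torus [SGA3, XXVI 2.3].

**Proposition 5.1.** *In case (d) with $S_i$ classical, $Q$ has a lift with image $G$.*

*Proof.* Here $\mathfrak n=\mathfrak s$, and $\tilde{\mathfrak n}$ is the derived Lie algebra of a semisimple group scheme over $\tilde U$. A generic Borel subgroup extends over $\tilde U$ by properness. So this group scheme has a maximal torus.

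Let $\mathfrak t$ be the intersection of the Lie algebra of the torus with $\tilde{\mathfrak n}$. Étale locally, $\mathfrak t$ is spanned by the coroot vectors $h_\alpha$, and $h_\alpha^{[p]}=h_\alpha$. It is self-centralizing in $\tilde{\mathfrak n}$, since $\alpha(h_\alpha)=2$.

Locally, the commuting operators $\operatorname{ad}h_\alpha$ act diagonalizably on $\mathcal O D\oplus\tilde{\mathfrak n}$. The weight-zero component of $D$ is a connection killing all $h_\alpha$. Such connections form a torsor under $I\mathfrak t$, so one exists globally. Its $p$-curvature centralizes $\mathfrak t$, hence lies in $J\mathfrak t$. The horizontal sections of $\mathfrak t$ form a torus over $R$. Proposition 3.1(b) now gives a lift.

For any lift $P$, the corresponding semisimple $K$-group has a pair of opposite Borel subgroups. The Lie algebras of their unipotent radicals consist of $p$-nilpotent elements and generate $\mathfrak n_{P,K}$. By Corollary 3.2(2), a lift with maximal image has image $G$. ∎

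## 6. Case (d): nonclassical algebras

### 6.1. Facts from the classification

Let $S$ be simple and not classical. We use the following facts from [Str, §§4.2, 4.3, 7.1]; see also [PS, §3].

The algebra $S$ has a decreasing Lie filtration $S_{(i)}$ preserved by all $k$-automorphisms. The graded algebra $L=\operatorname{gr}S$ is either a Melikian algebra $\mathsf M(n_1,n_2)$, or satisfies
$$X(m;\underline n)^{(\infty)}\subset L\subset CX(m;\underline n),\qquad X\in\{\mathsf W,\mathsf S,\mathsf H,\mathsf K\}.$$
Here $(\infty)$ denotes the stable derived algebra, and $CX$ is the conformal version of $X$, equal to $X$ for $\mathsf W$ and $\mathsf K$. The lowest degree of $L$ is $-2$ for $\mathsf K$, $-3$ for $\mathsf M$, and $-1$ otherwise. The variable $x_i$ has weight $w_i=1$, except that the last variable of $\mathsf K$ has weight $2$ and both variables of $\mathsf M$ have weight $3$.

**(L1)** $L_{-1}$ generates $L_{<0}$. No nonzero element of $L_{\ge0}$ commutes with $L_{-1}$. For $i\ge2$, no nonzero element of $L_{-i}$ commutes with $L_1$. The algebra $L_0$ acts on $L_{-1}$ as $\mathfrak{gl}$, $\mathfrak{sl}$, $\mathfrak{sp}$ or $\mathfrak{csp}$. We have $\dim L_{-1}=1$ only for $L=\mathsf W(1;n)$.

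**(L2)** The derivations of $L$ of negative degree are spanned by $\operatorname{ad}L_{<0}$ and the operators $\partial_i^{p^j}$ with $0<j<n_i$. Each of the latter is $(\operatorname{ad}v)^{p^j}$ for some $v\in L_{-w_i}$.

The reference gives (L2) for the simple graded algebras. It follows for $L$, since $L^{(\infty)}$ is stable under derivations and has zero centralizer in $L$. By (L2), every homogeneous derivation of $L$ of negative degree is the leading term of an element of $S_p$.

We also use embeddings $\mathsf W(1;n_i)\to L$ that multiply degrees by $w_i$. They send $f(x)\partial_x$ to:

* $f(x_i)\partial_i$, for $\mathsf W$ and $\mathsf M$;
* $f(x_i)\partial_i-f'(x_i)x_l\partial_l$, for $\mathsf S$ (any $l\ne i$) and $\mathsf H$ ($l$ the index conjugate to $i$);
* a scalar multiple of the contact field with Hamiltonian $f(x_i)x_l$ ($l$ conjugate to $i$), or $f(x_m)$ if $i=m$, for $\mathsf K$.

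For $j\geq1$, the operator $\partial_i^{p^j}$ restricts to $\partial_x^{p^j}$ on this subalgebra, and $\partial_r^{p^j}$ restricts to zero for $r\ne i$.

### 6.2. The orbit of the filtration

Put $k_\epsilon=k[\epsilon]/(\epsilon^{p+1})$. The first lemma is a nonvanishing statement for Gerstenhaber's squaring obstruction; compare [Vi].

**Lemma 6.1.** *Let $E\ne0$ be a derivation of $L$ of degree $-s<0$. There is no automorphism of $L\otimes k_\epsilon$ of the form*
$$\varphi=\sum_{i=0}^{p-1}\epsilon^iE^i/i!+\epsilon^p\delta,\qquad\deg\delta=-ps.$$

*Proof.* By (L2) and degrees, $E$ is either inner or of the form $\sum c_i\partial_i^{p^j}$ for a single $j\ge1$.

*Outer derivations.* Choose $i$ with $c=c_i\ne0$, and work in $\mathsf W(1;n_i)$. Put $h=x\partial_x$ and $a=x^{(p^j)}h$. Since $h(x^{(p^j)})=0$, we have $[a,h]=0$ and $(\operatorname{ad}a)^p\partial_x=0$. For degree reasons $\delta$ kills $a$ and $\partial_x$. So $\varphi(a)=a+c\epsilon h$ and $\varphi(\partial_x)=\partial_x$. Applying $\varphi$ gives
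$$0=(\operatorname{ad}a+c\epsilon\operatorname{ad}h)^p\partial_x=-c^p\epsilon^p\partial_x,$$
a contradiction.

*Inner derivations.* Let $E=\operatorname{ad}v$ with $v\in L_{-s}$. Exclude for the moment the Melikian algebras with $s=1,2$. The linear changes of variables in $X(m;\underline1)^{(\infty)}$, or in $\mathsf W(2;\underline1)\subset\mathsf M$, are transitive on the lines of $L_{-s}$. So there is an embedding $\mathsf W(1;1)\to L$, multiplying degrees by $s$, with $v=c\partial_x$ and $c\neq0$.

Put $a=x^2\partial_x$ and $b=x^3\partial_x$. Then
$$(\operatorname{ad}a)^{p-3}b=(p-3)!\,x^p\partial_x=0.$$
The elements $\delta a$ and $\delta b$ have degree at most $-3s$, so they vanish. Thus $\varphi$ acts on $a$ and $b$ by $x\mapsto x+c\epsilon$. Applying $\varphi$ gives $(p-3)!\,c^p\epsilon^p\partial_x=0$, again a contradiction.

*The remaining Melikian cases.* Here $\varphi$ fixes $\partial_1,\partial_2\in L_{-3}$. So it preserves the common kernel of the $(\operatorname{ad}\partial_i)^p$, which is $\mathsf M(1,1)\otimes k_\epsilon$. Comparing coefficients of $\epsilon^p$ shows that the cocycle
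$$\operatorname{Sq}(v)(a,b)=\sum_{i=1}^{p-1}\frac{[E^ia,E^{p-i}b]}{i!\,(p-i)!}$$
is a coboundary on $\mathsf M(1,1)$. Up to scalars and $\mathrm{SL}_2(k)$, the element $v$ is $1\in L_{-2}$ or $\tilde\partial_1\in L_{-1}$. But $\operatorname{Sq}(1)$ and $\operatorname{Sq}(\tilde\partial_1)$ are nonzero in $H^2(\mathsf M(1,1),\mathsf M(1,1))$, by [Vi, Theorem 1.1 and §3]. ∎

**Lemma 6.2.** *Let $A$ be a local group acting on $S$ and containing the height one group $N_S$ with Lie algebra $S_p$. Then the orbits of the filtration under $A$ and under $N_S$ coincide, as subschemes of the flag variety of $S$.*

*Proof.* Split the filtration, so that $S=L$ as vector spaces. The bracket of $S$ is $\mu=\mu_0+\mu_1+\cdots$, where $\mu_j$ has degree $j$ and $\mu_0$ is the bracket of $L$.

Call a linear map $\varphi=1+\sum_{i\geq 1}\epsilon^i\varphi_i$ over $k[\epsilon]/(\epsilon^r)$ *admissible* if $\mu'=\varphi^{-1}\mu(\varphi\,\cdot,\varphi\,\cdot)$ has no component of negative degree. The points of the $A$-orbit $\mathcal X$ are Lie filtrations. So each point of $\mathcal X$ over $k[\epsilon]/(\epsilon^r)$ is the image of the standard filtration under an admissible map.

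Take $r=2$. If the lowest component of $\varphi_1$ has negative degree, it is a derivation of $L$. By (L2), we can subtract elements of $S_p$ from $\varphi_1$ until it preserves the filtration. Thus $S_p$ surjects onto the tangent space of $\mathcal X$. If this space has dimension $d$, the $N_S$-orbit has length $p^d$.

The coordinate ring of a homogeneous space of a local group is a truncated polynomial ring [DG, III, §3, no. 6]:
$$\mathcal O(\mathcal X)\cong k[z_1,\dots,z_d]/(z_i^{p^{e_i}}).$$
So if $\mathcal X$ is larger than the $N_S$-orbit, some $e_i\ge2$. There is then an admissible $\varphi$ over $k_\epsilon$ such that $\varphi_1$ has a nonzero component of negative degree. We show that this is impossible.

Let $s$ be the maximum of $e/i$ over all nonzero components of degree $-e$ of the $\varphi_i$. It is positive and has finitely many possible values. Among admissible maps with the given $\varphi_1$, choose one minimizing $s$.

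Give $\epsilon$ degree $s$. All terms of $\varphi$ then have nonnegative total degree. Its part of total degree zero is
$$\bar\varphi=1+\sum_{i=1}^p\epsilon^iE_i\ne1,\qquad\deg E_i=-si.$$
Taking total degree zero in $\varphi\mu'=\mu(\varphi\,\cdot,\varphi\,\cdot)$ shows that $\bar\varphi$ is an automorphism of $L\otimes k_\epsilon$. In particular $E=E_1$ is a derivation.

Suppose that $2\le i<p$ and that $E_j=E^j/j!$ for $j<i$. Then $E_i-E^i/i!$ is a derivation of degree $-si$. If it is nonzero, it is the leading term of some $\Delta\in S_p$. Since $(\epsilon^i)^p=0$, the truncated exponential $\exp(-\epsilon^i\Delta)$ is an automorphism of $S\otimes k_\epsilon$. Multiplying $\varphi$ on the left by it preserves admissibility and $\varphi_1$, and does not increase $s$. So $s$ is unchanged, and we have achieved $E_i=E^i/i!$.

We may therefore assume $E_i=E^i/i!$ for all $i<p$. Lemma 6.1 forces $E=0$. Then $E_p$ is a derivation, and the same operation removes it. This gives $\bar\varphi=1$, contradicting the minimality of $s$. ∎

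### 6.3. Surjective lifts

Let $S'$ be the preimage of $[L_0,L_0]$ in $S_{(0)}$.

**Lemma 6.3.** *Let $\mathfrak k\subset S$ be a subalgebra containing $S'$. If $\mathfrak k$ is stable under a derivation that does not preserve the filtration, then $\mathfrak k=S$.*

*Proof.* The algebra $\operatorname{gr}\mathfrak k$ contains $[L_0,L_0]+L_{>0}$. It is stable under the leading term $E$ of the derivation. We find a nonzero element of negative degree in $\operatorname{gr}\mathfrak k$ as follows.

* If $E$ is outer, apply it to $x^{(p^j)}\partial_x$ in a suitable $\mathsf W(1;n_i)$.
* If $E$ is inner of degree at most $-2$, apply it to $L_1$.
* If $E$ has degree $-1$ and $\dim L_{-1}>1$, apply it to $[L_0,L_0]$.
* If $E$ has degree $-1$ and $L=\mathsf W(1;n)$, apply it twice to $L_1$.

Bracketing with $L_1$, we see that $\operatorname{gr}\mathfrak k$ meets $L_{-1}$. By irreducibility and (L1), it contains $L_{<0}$. If $L=\mathsf W(1;n)$, it also contains $[L_{-1},L_1]=L_0$, and we are done.

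Otherwise $S/\mathfrak k$ is a quotient of $S_{(0)}/S'$, so it has dimension at most one. It is therefore killed by $[\mathfrak k,\mathfrak k]$. It is also killed by $\mathfrak k\cap S_{(0)}$, since $[S_{(0)},S_{(0)}]\subset S'$. These two subspaces span $\mathfrak k$, because $L_{<0}\subset[\operatorname{gr}\mathfrak k,\operatorname{gr}\mathfrak k]$. Hence $\mathfrak k$ is a nonzero ideal of $S$. ∎

**Proposition 6.4.** *Suppose that we are in case (d) with $S_i$ nonclassical, and that Theorem B(1) holds for kernels of order less than $|N|$. Then $Q$ has a lift with image $G$.*

*Proof.* Filter $\mathfrak s=\bigoplus S_i$ by the sums of the standard filtrations. Let $G_*$ be the stabilizer of this filtration, and put $\mathfrak n_*=\operatorname{Lie}(N\cap G_*)$. We have $G_*\supset G_{\rm red}$.

Since $N=\prod N_{S_i}$, Lemma 6.2 shows that $N$ is transitive on $G/G_*$. So $G_*\to\bar G$ is surjective. Its kernel is smaller than $N$, and therefore $Q$ lifts to $G_*$. Choose such a lift $P$ with maximal image $H\subset G_*$, and put $\mathfrak h=\operatorname{Lie}(H\cap N)$.

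*Step 1: $\mathfrak h$ contains $\bigoplus S_i'$.* The algebra $\mathfrak s_{P,K}$ is filtered, and its centroid is a finite étale $K$-algebra. Over each field factor of the centroid, $\operatorname{gr}_0\subset\mathfrak{gl}(\operatorname{gr}_{-1})$ is a form of one of the linear algebras in (L1). It is the split form. This is clear for $\mathfrak{gl}$ and $\mathfrak{sl}$. In the symplectic cases, the line of bilinear forms invariant under the derived algebra is defined over the field.

Hence $[\operatorname{gr}_0,\operatorname{gr}_0]$ is generated by elements acting nilpotently on $\operatorname{gr}_{-1}$. By (L1), a derivation of degree zero that vanishes on $\operatorname{gr}_{-1}$ is zero. So all lifts of these elements are $p$-nilpotent, as are all elements of positive filtration degree. Corollary 3.2(2), applied to $G_*$, proves the assertion.

*Step 2: enlarging the image.* Since $\operatorname{gr}_0$ is split, there is $y\in\mathfrak s_{P,K}$ of filtration degree zero with eigenvalue $1$ on $\operatorname{gr}_{-1}$. Choose a generalized eigenvector $x$ of $\operatorname{ad}y$ with eigenvalue $1$ and filtration degree exactly $-1$. For a large power $q$ of $p$, put $\tau=y^{[q]}$. Then
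$$\tau\in(\mathfrak n_*)_{P,K},\qquad x\notin(\mathfrak n_*)_{P,K},\qquad[\tau,x]=x.$$

Let $\mathfrak e$ be the restricted algebra generated by $x$. Let $\mathfrak e'$ be the span of the $x^{[p^i]}$ with $i\ge1$; it commutes with $\tau$. Choose a flexible $\mathfrak c\subset\mathfrak e$ with toral quotient. Then $\mathfrak e=\mathfrak c+\mathfrak e'$, so $x+z\in\mathfrak c$ for some $z\in\mathfrak e'$. Since $[\tau,x+z]=x$, the algebra $\mathfrak c$ is not contained in $(\mathfrak n_*)_{P,K}$. Corollary 3.2(2), now applied to $G$, gives a lift with image $H'\supsetneq H$.

*Step 3: $H'=G$.* By maximality, $H'\not\subset G_*$. Since $H'=H(H'\cap N)$, the algebra $\mathfrak h'=\operatorname{Lie}(H'\cap N)$ contains an element that fails to preserve the filtration of some $S_i$. Step 1 and Lemma 6.3, applied to $\mathfrak h'\cap S_i$, give $S_i\subset\mathfrak h'$. As $H'\supset G_{\rm red}$, all the $S_j$ lie in $\mathfrak h'$. Hence $\mathfrak h'=\mathfrak n$ and $H'=G$. ∎

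## 7. Étale covers with many logarithmic forms

A multiplicative chief factor gives no flexible subalgebras. To realize such factors, we choose the étale part of the torsor in advance.

In this section groups are ordinary finite groups. A group is *quasi-$p$* if it is generated by its $p$-subgroups. A pair $(\Pi,\Sigma)$ is *realizable* if there is a connected étale $\Pi$-cover of $\mathbb A^1$ with $\Sigma$ as an inertia group at infinity. We use the following known results.

**(E1)** The profinite group $\pi_1(U)$ is projective [Se].

**(E2)** If $\Pi$ is quasi-$p$ and $\Sigma$ is a Sylow $p$-subgroup, then $(\Pi,\Sigma)$ is realizable ([Ra] and [H1, Theorem 2]).

**(E3)** Suppose that $\Pi$ is generated by subgroups $\Pi_i$ containing a common $p$-subgroup $\Sigma$, with each $(\Pi_i,\Sigma)$ realizable. Then $(\Pi,\Sigma)$ is realizable [Ra, Théorème 2.2.3].

**(E4)** Let $\Gamma=\Pi\Gamma_1$ with $\Pi$ normal. Suppose that $\Gamma_1$ normalizes a $p$-subgroup $\Sigma\subset\Pi$ and that $(\Pi,\Sigma)$ is realizable. Given a connected étale $\Gamma_1$-cover of $U$, there is a connected étale $\Gamma$-cover of $U$ with the same $\Gamma/\Pi$-quotient, whose inertia groups are conjugate to subgroups of $\Sigma\Gamma_1$. This is Harbater's patching theorem [H4, Theorems 2.1 and 4.1], in the form [Da, Theorem 4.8].

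For a smooth curve $C$, let $\Lambda(C)$ be the $\mathbb F_p$-space of regular $1$-forms fixed by the Cartier operator $\mathcal C$.

**Proposition 7.1.** *Let $\Pi$ be a normal quasi-$p$ subgroup of $\Gamma$, and let $c$ be an integer. Every surjection $\pi_1(U)\to\Gamma/\Pi$ lifts to a surjection onto $\Gamma$ whose cover $U_1$ satisfies*
$$|(V\otimes\Lambda(U_1))^\Gamma|>c$$
*for every simple $\mathbb F_p[\Gamma]$-module $V$ on which $\Pi$ acts nontrivially.*

*Proof.* Let $Y$ be the sum of $n$ copies of each such $V$. This set of simple modules is closed under duality. By Clifford's theorem, $Y$ is a sum of nontrivial simple $\Pi$-modules.

Let $\Sigma$ be a Sylow $p$-subgroup of $\Pi$. Each simple summand has a nonzero $\Sigma$-fixed vector, and that vector is not $\Pi$-fixed. Hence the groups $y\Pi y^{-1}$, for $y\in Y^\Sigma$, generate $Y\rtimes\Pi$. They all contain $\Sigma$. By (E2) and (E3), $(Y\rtimes\Pi,\Sigma)$ is realizable.

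The Frattini argument and (E1) lift the given surjection to the normalizer of $\Sigma$ in $\Gamma$. Call the image $\Gamma_1$. By (E4), there is a connected $(Y\rtimes\Gamma)$-cover lifting the given cover, whose inertia groups meet $Y$ trivially. Let $U_1$ be its quotient by $Y$.

The completion $\bar U_1$ then has a connected étale $Y$-cover, compatibly with $\Gamma$. Serre duality identifies $\Lambda(\bar U_1)$ with the dual of $H^1(\bar U_1,\mathbb F_p)$. So $\Lambda(\bar U_1)$ surjects onto $Y$ as a $\Gamma$-module.

Cartier-fixed forms have at most simple poles, with residues in $\mathbb F_p$. Thus $\Lambda(U_1)/\Lambda(\bar U_1)$ has dimension at most $|\Gamma|\cdot|\bar U\setminus U|$, independently of $n$. Its $\operatorname{Ext}^1$ with values in $V$ is therefore bounded. It follows that $\dim\operatorname{Hom}_\Gamma(\Lambda(U_1),V)\to\infty$ as $n\to\infty$.

Finally, $\Lambda(U_1)$ is a projective $\mathbb F_p[\Gamma]$-module (compare [Na]). Indeed, $\Omega(U_1)$ is projective because $\mathcal O(U_1)$ has an element of trace one. The map $1-\mathcal C$ is surjective on it by the proof of Proposition 3.1(b), so its kernel is a direct summand.

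A finite projective module over a group algebra has isomorphic head and socle. Hence $(V\otimes\Lambda(U_1))^\Gamma=\operatorname{Hom}_\Gamma(V^*,\Lambda(U_1))$ also grows without bound. ∎

## 8. Proof of Theorem B

We begin with a remark on étale kernels.

$(\dagger)$ If $N$ is étale, then $G=\bar G\times_{\pi_0(\bar G)}\pi_0(G)$. So lifting a homomorphism from $\bar G$ to $G$ amounts to lifting its étale part. If the resulting maps to $\bar G$ and $\pi_0(G)$ are both surjective, so is the lift, since its image contains $G_{\rm red}\supset N$.

**Proof of B(1).** We induct on $|N|$. Replacing $\bar G$ by the image, we may assume that the homomorphism is surjective. If $N$ has a proper nontrivial subgroup normal in $G$, lift in two steps. Otherwise $N$ is minimal normal, hence étale or local. In the étale case use $(\dagger)$ and (E1). In the local case use Proposition 4.3, 5.1 or 6.4. ∎

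**Proof of B(2).** Put $\Gamma=\pi_0(G)$ and $\Pi=\pi_0(N)$. The hypothesis implies that $\Pi$ is quasi-$p$. Apply Proposition 7.1 with $c=|G|^{|G|}$. By $(\dagger)$, this gives a surjective lift to $G/N^0$.

Choose a chain $N^0=N_0\supset\dots\supset N_r=1$ of normal subgroups of $G$, with $N_i/N_{i+1}$ minimal normal in $G/N_{i+1}$. We lift surjectively along this chain. The cover $U_1$ does not change in the process. Propositions 4.3, 5.1 and 6.4 handle every step except those of type (b).

Consider a step of type (b). Replace $G$ and $N$ by their quotients by $N_{i+1}$, and let $A$ be the minimal normal subgroup in question. Then $A=V\otimes\mu_p$ for a simple $\mathbb F_p[\Gamma]$-module $V$, and $A$ is central in $G^0$. Lifts exist by Proposition 4.3. If a lift has image $H\neq G$, then $H\cap A$ is normal in $G$ and hence trivial. So $H$ is a complement to $A$, and $H$ determines the lift.

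Suppose that $\Pi$ acts trivially on $V$. Then $N$ centralizes $A$. For a complement $H$, the subgroup $M=N\cap H$ would be normal in $G$, with $N/M\cong A$. The hypothesis excludes this. So every lift is surjective.

Suppose that $\Pi$ acts nontrivially on $V$. A complement $H=H^0\rtimes G_{\rm red}$ is determined by the projection $G^0=A\times H^0\to A$. The group $G^0$ has at most $|G|$ characters, so there are at most $|G|^{\dim V}\le c$ complements. By (2), the lifts form a torsor under the kernel of $\Psi$ for the twist of $\operatorname{Lie}A$. By descent from $U_1$, this kernel is isomorphic to $(V\otimes\Lambda(U_1))^\Gamma$, which has more than $c$ elements. So some lift is surjective. ∎

## 9. Proof of Theorem C

Now $p$ is arbitrary, and we may shrink $U$ freely. By induction we may assume that the kernel $N$ is minimal normal.

Harbater [H3] and Pop [Po] proved that every finite embedding problem for the absolute Galois group of $K$ has a surjective solution. Together with $(\dagger)$, this settles the case where $N$ is étale. So let $N$ have height one, and extend the given torsor over $U$.

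Let $\mathfrak e$ be an abelian restricted $R$-algebra as in §3. After shrinking $U$, there is an exact sequence
$$0\to\mathfrak c\to\mathfrak e\to\mathfrak t\to0\tag{4}$$
with $\mathfrak c_K$ flexible and $\mathfrak t$ a torus over $R$. By both parts of Proposition 3.1, $\Psi$ is then surjective for $\mathfrak e$. Apply this to the algebra generated by the $p$-curvature of any connection. We conclude that a lift exists over $K$.

Choose a lift $P$ over $K$ with maximal image $H$, and suppose that $H\ne G$. Extend $P$ over a smaller $U$. Choose $x\in\mathfrak n_P\setminus\mathfrak h_P$, let $\mathfrak e$ be the restricted algebra it generates, and arrange (4). By Corollary 3.2(2), $\mathfrak c\subset\mathfrak h_P$. So the image $\mathfrak t'$ of $\mathfrak e_K\cap\mathfrak h_{P,K}$ is a proper subspace of $\mathfrak t_K$.

Fix $\mathfrak p$ and $n$ as in Lemma 2.2, with $n\geq1$. Let $R_1$ be a finite étale extension of $R$ that splits $\mathfrak t$. Consider the elements
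$$B_0=\operatorname{Tr}\bigl((\partial f/f)\otimes\tau\bigr)\in\tilde K\otimes\mathfrak t,$$
where $\tau=\tau^{[p]}\in\mathfrak t\otimes R_1$, and $f\in R_1^{1/p}$ is congruent to $1$ modulo $\mathfrak p^n$. They satisfy $\Psi(B_0)=0$, because logarithmic forms are Cartier-fixed. They vanish modulo $\mathfrak p^n$. They span $\tilde K\otimes\mathfrak t$, because the values of $df/f$ can be prescribed on any other fibre.

Choose $B_0\notin\tilde K\otimes\mathfrak t'$, and remove its poles from $U$. Proposition 3.1(a), applied to $\mathfrak p^n\mathfrak c$, lifts $B_0$ to an element $B\in\mathfrak p^nI\otimes\mathfrak e$ with $\Psi(B)=0$. By Lemma 2.2, the connection $D+B$ defines a lift whose image strictly contains $H$. This contradiction shows that $H=G$. ∎

## References

* [AE] M. Antei, M. Emsalem, *Galois closure of essentially finite morphisms*, J. Pure Appl. Algebra 215 (2011).
* [AM] M. Artin, J. S. Milne, *Duality in the flat cohomology of curves*, Invent. Math. 35 (1976).
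* [An] G. Anderson, *An elementary approach to L-functions mod p*, J. Number Theory 80 (2000).
* [Bl] R. Block, *Determination of the differentiably simple rings with a minimal ideal*, Ann. of Math. 90 (1969).
* [BS] A. Borel, T. A. Springer, *Rationality properties of linear algebraic groups II*, Tôhoku Math. J. 20 (1968).
* [CZ] T.-H. Chen, X. Zhu, *Non-abelian Hodge theory for algebraic curves in characteristic p*, Geom. Funct. Anal. 25 (2015).
* [Da] S. Das, *On the Inertia Conjecture and its generalizations*, arXiv:2002.04934.
* [DG] M. Demazure, P. Gabriel, *Groupes algébriques*, Masson, 1970.
* [H1] D. Harbater, *Formal patching and adding branch points*, Amer. J. Math. 115 (1993).
* [H2] D. Harbater, *Abhyankar's conjecture on Galois groups over curves*, Invent. Math. 117 (1994).
* [H3] D. Harbater, *Fundamental groups and embedding problems in characteristic p*, Contemp. Math. 186 (1995).
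* [H4] D. Harbater, *Abhyankar's conjecture and embedding problems*, J. reine angew. Math. 559 (2003).
* [Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).
* [KY] M. Kochetov, V. Yadav, *Gradings by cyclic groups on classical simple Lie algebras in prime characteristics*, arXiv:2608.05023.
* [Na] S. Nakajima, *Equivariant form of the Deuring–Šafarevič formula for Hasse–Witt invariants*, Math. Z. 190 (1985).
* [No] M. V. Nori, *The fundamental group-scheme*, Proc. Indian Acad. Sci. Math. Sci. 91 (1982).
* [O1] S. Otabe, *On a purely inseparable analogue of the Abhyankar conjecture for affine curves*, Compos. Math. 154 (2018); arXiv:1705.05979.
* [O2] S. Otabe, *An embedding problem for finite local torsors over twisted curves*, arXiv:1903.00726.
* [OTZ] S. Otabe, F. Tonini, L. Zhang, *A generalized Abhyankar's conjecture for simple Lie algebras in characteristic p > 5*, arXiv:2003.03240.
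* [Po] F. Pop, *Étale Galois covers of affine smooth curves*, Invent. Math. 120 (1995).
* [PS] A. Premet, H. Strade, *Classification of finite dimensional simple Lie algebras in prime characteristics*, arXiv:math/0601380.
* [Ra] M. Raynaud, *Revêtements de la droite affine en caractéristique p > 0 et conjecture d'Abhyankar*, Invent. Math. 116 (1994).
* [RTZ] M. Romagny, F. Tonini, L. Zhang, *The arithmetic local Nori fundamental group*, arXiv:1711.06898.
* [Se] J.-P. Serre, *Construction de revêtements étales de la droite affine en caractéristique p*, C. R. Acad. Sci. Paris 311 (1990).
* [SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes III*, Lecture Notes in Math. 153.
* [Ste] R. Steinberg, *Automorphisms of classical Lie algebras*, Pacific J. Math. 11 (1961).
* [Str] H. Strade, *Simple Lie algebras over fields of positive characteristic* I–III, de Gruyter. Section numbers refer to volume I.
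* [Vi] F. Viviani, *Deformations of the restricted Melikian Lie algebra*, arXiv:math/0702594.
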